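# Depth-First Search in Polylogarithmically Many Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic streaming algorithm that computes a depth-first search tree of an undirected $n$-vertex graph in $O(\log^8 n)$ passes and $O(n\log^2 n)$ bits. The best previous bound in $\tilde O(n)$ space was $\tilde O(\sqrt n)$ passes. The algorithm uses only spanning forests and greedy packings. Randomized implementations take polylogarithmically many passes in turnstile streams, $\tilde O(D+\sqrt n)$ rounds in CONGEST, and near-linear work with polylogarithmic depth on a PRAM.

## 1. Introduction

Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges, diameter $D$ and a given root. A *DFS tree* is a spanning tree with this root such that every edge of $G$ joins an ancestor and a descendant. A *semi-streaming* algorithm reads the edges in arbitrary order, in several passes, using $\tilde O(n)=n\,\mathrm{polylog}\,n$ bits. Can it compute a DFS tree in polylogarithmically many passes?

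### Previous results

**Streaming.** The problem was discussed by Farach-Colton, Hsu, Li and Tsai [9]. Khan and Mehta [15] report that a polylogarithmic bound "is considered hard", and give $\lceil n/k\rceil$ passes with $O(nk)$ words. Chang, Farach-Colton, Hsu and Tsai [4] achieve $\tilde O(\sqrt n)$ semi-streaming passes. Their algorithm is deterministic for insertion-only streams and randomized for turnstile streams, which also contain deletions. This is still the best bound cited in December 2026 by Cheung, Tsai and Yen [6], who give a one-pass insertion-only algorithm using $O(n^{3/2}\log n)$ bits.

**Distributed.** In CONGEST, each edge carries $O(\log n)$ bits per round. Awerbuch [3] gave an $O(n)$-round algorithm. Ghaffari and Parter [11] obtained $\tilde O(\sqrt{Dn}+n^{3/4})$ rounds in general and $\tilde O(D)$ rounds for planar graphs. The planar result was derandomized in [14].

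**Parallel.** Aggarwal and Anderson [1] obtained polylogarithmic depth by a reduction to minimum-weight perfect matching. Weighted bipartite matching is now known to be in NC [5], but this route needs large polynomial work. Ghaffari, Grunau and Qu [10] obtained $\tilde O(m)$ work with $\tilde O(\sqrt n)$ depth.

### New results

**Theorem 1.** A deterministic polynomial-time algorithm computes a DFS tree from an insertion-only stream in $O(\log^8 n)$ passes, using $O(n\log^2 n)$ bits.

**Theorem 2.** With high probability, a DFS tree can be computed:

- **(a)** from a turnstile stream, in $\mathrm{polylog}\,n$ passes and $\tilde O(n)$ bits;
- **(b)** in CONGEST, in $\tilde O(D+\sqrt n)$ rounds, and in $\tilde O(D)$ rounds if $G$ excludes a fixed minor;
- **(c)** on a PRAM, with $\tilde O(m)$ work and $\mathrm{polylog}\,n$ depth.

Theorem 1 settles the streaming problem. As a by-product, part (c) answers the second open question of [10]. We have not optimized the logarithmic factors.

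### Approach

Following [1], we maintain disjoint paths whose removal halves the graph, and we reduce their number. Our starting point is the path reduction of Ghaffari, Grunau and Qu [10]; related procedures appear in [13, 4]. It replaces exact matching by many simultaneous searches, coordinated by maximal matchings. A search that is stuck backtracks and leaves *dead* vertices, which are cut off from the paths it was seeking. The process stops early, because a small unfinished remainder can be absorbed in the path count.

Those searches move one vertex at a time, which causes the $\sqrt n$ bound. We instead let each path find its backtracking point by binary search. Two ingredients make this possible.

1. A low-degree hierarchy reduces each probe to a bipartite assignment problem. It is a relaxed form of the hierarchy of Duan and Pettie [8]. We build it by greedy merging, in the spirit of [7].
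2. A failed probe is certified by a vertex cut, which must be added to the separator. We choose the cut so that most of its vertices can each be used to join two paths. A large cut therefore pays for itself, while a small cut is affordable.

## 2. Notation and greedy primitives

Fix $\ell=\lfloor\log_2 n\rfloor+1$, so that $n<2^\ell$. We keep this value when working in subgraphs. Two disjoint vertex sets are *adjacent* if an edge joins them. A single vertex counts as a path, and "disjoint" means vertex-disjoint.

For a path $s$, let $\beta(s)\le\ell$ be the number of binary digits of its vertex count, with $\beta(\emptyset)=0$. To *halve $s$ at a vertex $y$*, write $s=s'ys''$ with $|s'|\ge|s''|$, take away $y$ and $s'$, and keep $s''$. This lowers $\beta(s)$ by at least 1. Empty paths are discarded.

We use two primitives on a bipartite graph whose sides are called *centers* and *leaves*.

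- A **maximal $K$-star packing** is a family of disjoint stars, each with one center and exactly $K$ leaves, such that every unused center has fewer than $K$ unused neighbors.
- A **maximal $b$-assignment** assigns some leaves to adjacent centers, at most $b$ to each. Every center adjacent to an unassigned leaf must be *full*, meaning that it has $b$ leaves.

Sections 3–5 describe the algorithm. Sections 6 and 7 implement it.

## 3. Three lemmas

Let $F$ be an induced subgraph of $G$. Let $H$ be any subgraph of $G$, with its missing vertices regarded as isolated. A *levelling* $\lambda:V(F)\to\{1,\dots,\ell\}$ is *supported by $H$* if the following holds for every $j$:

> Any two level-$j$ vertices in the same component of $F[\lambda\le j]$ lie in the same component of $H$.

This property survives deleting vertices from $F$ and adding edges to $H$.

**Lemma 3 (stars).** Let $F$ have a levelling supported by $H$, and let $K\ge2$. Let $\mathcal U$ be a family of disjoint vertex sets outside $F$, called terminals. One can find disjoint $K$-element subfamilies $\mathcal U_1,\dots,\mathcal U_q$ of *used* terminals, trees $J_1,\dots,J_q$ in $F$, and a set $W\subseteq V(F)$ such that:

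- **(a)** each terminal in $\mathcal U_i$ has a chosen edge to $J_i$;
- **(b)** each $J_i$ has maximum degree at most $K+1$, and each vertex lies in at most $\ell$ of the trees;
- **(c)** each vertex of $W$ is connected in $H$ to some $J_i$;
- **(d)** each component of $F-W$ is adjacent to fewer than $K$ unused terminals.

*Proof.* A *level-$j$ cell* is a component of $F[\lambda\le j]$ that contains a level-$j$ vertex. Its *core* is its set of level-$j$ vertices.

For $j=1,\dots,\ell$, compute a maximal $K$-star packing. Its centers are the level-$j$ cells and its leaves are the terminals not yet used. For each star, choose an edge from each of its terminals into the cell. Let $J_i$ be the minimal subtree of a spanning tree of the cell that contains the endpoints of these edges and one core vertex. Let $W$ be the union of the cores of the used cells.

Part (a) is immediate. Part (b) holds because $J_i$ has at most $K+1$ leaves and the cells of one level are disjoint. Part (c) holds because each core lies in one component of $H$.

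For (d), let $R$ be a component of $F-W$, and let $j$ be its largest level. Then $R$ lies in a level-$j$ cell $C$ and contains a core vertex of $C$. That vertex is not in $W$, so $C$ is unused. By maximality, $C$ is adjacent to fewer than $K$ unused terminals, and hence so is $R$. ∎

**Lemma 4 (hierarchy).** For any induced subgraph $F$, one can find a levelling supported by a graph $H\subseteq F$ of maximum degree $O(\ell^2)$.

*Proof.* We maintain a set $B$ of vertices without a level. Initially $B=V(F)$ and $H$ has no edges. Before round $i$, the graph $F-B$ has a levelling that is supported by $H$ and uses only levels below $i$. A *class* is a nonempty intersection of $B$ with a component of $H$. Round $i$ is as follows.

1. Compute a maximal matching between adjacent classes, with one edge of $F$ for each matched pair.
2. Apply Lemma 3 to $F-B$, with $K=2$ and the unmatched classes as terminals.
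3. Add the matching edges, the trees and the chosen edges to $H$.
4. Give level $i$ to all vertices in classes that were neither matched nor used, and remove them from $B$.
5. Erase the levels of the vertices of $W$ and put them into $B$.

The support property persists for levels below $i$, since these levels only lose vertices. For level $i$, consider a path in the new $F-B$ and two consecutive level-$i$ vertices on it. They are adjacent, or both are adjacent to one component of the old $F-B-W$. In the first case they belong to the same class by step 1. In the second case they belong to the same class by Lemma 3(d). So the property holds for level $i$.

By Lemma 3(a) and (c), every component of the new $H$ that meets the new $B$ contains at least two old classes. The number of classes therefore at least halves, and $B$ is empty after $\ell$ rounds. By Lemma 3(b), each round adds $O(\ell)$ to any degree. ∎

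**Lemma 5 (pairing).** Suppose $\tau$ tokens are placed on the vertices of a graph $\Gamma$, within at most $c$ components. Suppose that at each vertex, the degree plus the number of tokens is at most $\Delta$. Then one can find at least $(\tau-c)/(8\Delta)$ disjoint paths, each joining the positions of two distinct tokens.

*Proof.* Root a spanning forest and process it from the leaves upward. A vertex holds its own tokens and at most one token from each child. If it holds an odd number, it passes one to its parent, or discards one if it is a root. The other tokens stop there.

At least $\tau-c$ tokens stop, and at most $\Delta$ stop at any one vertex. At each vertex $v$ where tokens stop, choose two of them. Let $P_v$ be the tree path between their original positions; its top vertex is $v$. There are at least $(\tau-c)/\Delta$ such paths. They are edge-disjoint, since each edge carries at most one token.

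A vertex shared by two of these paths must be the top of one of them, as otherwise both would use its parent edge. Call $P_w$ the *parent* of $P_v$ if $P_w$ uses the parent edge of $v$. Each path has at most one parent, and the parent has a higher top. So the intersection graph of the paths is a forest. The larger class of a 2-coloring contains at least half the paths. (Section 7 uses the slack in the constant.) ∎

## 4. The reduction step

In this section $G$ denotes a connected graph with $n_0\le n$ vertices. A *path separator* is a family $Q$ of disjoint paths such that every component of $G-V(Q)$ has at most $n_0/2$ vertices. As in [1], we partition it into families $L$ and $S$. Define

$$\Phi(L,S)=|L|+\frac1{10\ell}\sum_{s\in S}\beta(s).$$

**Proposition 6.** Given a path separator $L\sqcup S$ with $t=|L|\ge1$, one can find either

- **(i)** a path separator with at most $1.1t$ paths, or
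- **(ii)** a path separator $L'\sqcup S'$ with $|S'|\le|S|$ and $\Phi(L',S')\le\Phi(L,S)-\Omega(t/\ell^4)$.

The proof occupies the rest of this section. Put

$$K=8\ell,\qquad b=20K,\qquad F=G-V(L)-V(S).$$

Apply Lemma 4 to $F$ to obtain a levelling and a graph $H\subseteq F$.

### 4.1 The binary search

Number the vertices of each path $a\in L$ as $a_1,\dots,a_{|a|}$. We maintain indices $\mathrm{lo}(a)\le\mathrm{hi}(a)$, initially $0$ and $|a|$. Whenever $\mathrm{lo}(a)>0$, the path has a *contact*: a recorded edge or path that leaves $a$ at $a_{\mathrm{lo}(a)}$. Some paths will become *frozen*.

We also maintain three sets, all initially empty: a cut $X\subseteq V(F)$, a family $Y\subseteq S$, and a set $Z$ of *dead* vertices. They satisfy the following invariant.

> **(I)** $Z\subseteq (V(F)\setminus X)\cup V(L)$. The dead vertices of $a\in L$ are exactly the $a_j$ with $j>\mathrm{hi}(a)$. Every neighbor of a dead vertex lies in $Z\cup X\cup V(L)\cup V(Y)$.

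There are $\ell$ stages. At the start of a stage, a path $a\in L$ is *active* if it is not frozen and $\mathrm{lo}(a)<\mathrm{hi}(a)$. For each active path, set

$$\mathrm{mid}(a)=\left\lceil\frac{\mathrm{lo}(a)+\mathrm{hi}(a)}2\right\rceil,\qquad U_a=\{a_j:\mathrm{mid}(a)\le j\le\mathrm{hi}(a)\}.$$

When $a$ receives a new contact starting at $a_j\in U_a$, it replaces the old contact and we set $\mathrm{lo}(a)=j$. A stage has four steps.

**Step 1: stars.** Apply Lemma 3 to $F-X-Z$, with parameter $K$ and terminals $U_a$. If $U_a$ is used, its chosen edge becomes the contact of $a$. Let $A_0$ be the set of the other active paths.

Call the components of $F-X-Z-W$ *pockets*. Each pocket is adjacent to $U_a$ for fewer than $K$ paths $a\in A_0$.

**Step 2: assignments.** The *targets* are the vertices of $W$ and the paths of $S$. A *route* from $a\in A_0$ to a target is a path from $U_a$ to that target whose interior is empty or lies in one pocket. Consider the bipartite graph in which the targets are centers, the paths of $A_0$ are leaves, and adjacency means that a route exists.

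For $r=1,2,\dots$, compute a maximal $b$-assignment $M_r$ of $A_{r-1}$, with fresh capacities each time. Fix one route for each assigned path. Let $A_r$ be the set of paths left unassigned. Let $X_r\subseteq W$ and $Y_r\subseteq S$ be the targets that are full in $M_r$. By maximality,

$$\text{every target with a route from a path of }A_r\text{ belongs to }X_r\cup Y_r.\tag{1}$$

In particular, $X_{r+1}\subseteq X_r$. Let $\rho\ge1$ be the first index with

$$|X_{\rho+1}|\ge0.9\,|X_\rho|,$$

and stop after $M_{\rho+1}$. This condition holds when $X_\rho$ is empty, and $0.9^7<1/2$. Hence $\rho\le7\ell+1\le8\ell$.

Each path assigned in $M_1,\dots,M_\rho$ takes its route as its new contact.

**Step 3: backtracking.** For each $a\in A_\rho$, add $U_a$ and all pockets adjacent to $U_a$ to $Z$, and set $\mathrm{hi}(a)=\mathrm{mid}(a)-1$. Add $X_\rho$ to $X$ and $Y_\rho$ to $Y$.

To check (I), consider a neighbor of a newly dead vertex. If it lies in a pocket, it is dead. If it lies in $W$ or $V(S)$, then by (1) it lies in $X_\rho$ or $V(Y_\rho)$. Otherwise it lies in $V(L)$ or in the old $X\cup Z$.

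**Step 4: paying for the cut.** Each $x\in X_{\rho+1}$ is the end of $b$ routes of $M_{\rho+1}$. All these routes come from distinct paths of $A_\rho$. So all their vertices, except their targets, have just died.

Give each route with empty interior a private dummy pocket. Compute a maximal 2-assignment of pockets to vertices of $X_{\rho+1}$, where a pocket is adjacent to $x$ if one of the routes to $x$ uses it.

At most $2|X_{\rho+1}|$ pockets are assigned, and each carries fewer than $K$ routes. If $x$ is not full, all $b$ of its routes use assigned pockets. The number of non-full vertices is therefore at most

$$2K|X_{\rho+1}|/b=0.1\,|X_{\rho+1}|.$$

For each full $x$, join two routes to $x$, one through each of its assigned pockets. The result is a *connector*: a path through $x$ between dead vertices of two different paths of $L$. Freeze these two paths. The stage produces at least $0.81|X_\rho|$ disjoint connectors.

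### 4.2 The state after the last stage

The following three facts hold.

**(F1)** *Every unfrozen path has $\mathrm{lo}=\mathrm{hi}$.* In each stage an active path either receives a contact or backtracks. Either way, its gap $g=\mathrm{hi}-\mathrm{lo}$ becomes at most $\lfloor g/2\rfloor$. Initially $g<2^\ell$.

**(F2)** *There are between $0.81|X|$ and $|X|$ connectors. They are disjoint, each contains exactly one vertex of $X$, and each path of $L$ meets at most one.* The interior of a connector lies in the part of $F$ added to $X\cup Z$ during its stage. Later connectors avoid that part and avoid frozen paths.

**(F3)** *$|X|+|Y|\le t/10$.* An assignment has at most $t/b$ full targets, so $|X|+|Y|\le\ell t/b$.

### 4.3 If the dead set is large

Suppose $|Z|>n_0/2$. Take the paths of $L$, the paths of $Y$, and the vertices of $X$ as one-vertex paths. By (F3) there are at most $1.1t$ paths.

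Let $C$ be a component left after their removal. If $C$ meets $Z$, then (I) gives $C\subseteq Z\setminus V(L)\subseteq V(F)$. So $C$ lies in a component of $F$, and $|C|\le n_0/2$. If $C$ avoids $Z$, then $|C|\le n_0-|Z|<n_0/2$. This is outcome (i).

### 4.4 If the dead set is small

Suppose $|Z|\le n_0/2$. We claim that any family $Q'$ of disjoint paths satisfying

$$V(Q')\supseteq X\cup\big((V(L)\cup V(S))\setminus Z\big)\tag{2}$$

is a path separator. Indeed, by (I), a component of $G-V(Q')$ that meets $Z$ is contained in $Z$. A component that avoids $Z$ is contained in a component of $F$.

We will modify the paths, dropping only dead vertices. We then add each uncovered vertex of $X$ to $L$ as a one-vertex path. This ensures (2) and raises $\Phi$ by at most $|X|$.

Suppose a path with interior in $F$ joins $a_i$ to $a'_j$, where $a\ne a'$ are in $L$. To *merge along it*, replace $a$ and $a'$ by the single path formed from $a_1,\dots,a_i$, the interior, and $a'_j,\dots,a'_1$. This lowers $\Phi$ by 1.

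Let $\theta=\gamma t/\ell^4$, where $0<\gamma\le1/8$ is an absolute constant chosen below.

**Case 1: $|X|\ge\theta$.** Merge along all $p$ connectors. The ends of each connector are dead, so the dropped suffixes are dead. Exactly $|X|-p$ vertices of $X$ remain uncovered. By (F2), $\Phi$ falls by

$$p-(|X|-p)\ge0.62|X|\ge0.62\,\theta.$$

**Case 2: $|X|<\theta$.** We ignore the connectors. At most $2|X|<t/4$ paths are frozen. Hence at least $t/4$ unfrozen paths are of one of the three types below, and we act only on that type. By (F1), all vertices after the start of an unfrozen path's contact are dead.

*Type A: the path has no contact.* Then $\mathrm{hi}=0$ and the whole path is dead. Deleting these paths lowers $\Phi$ by at least $t/4$.

*Type B: the contact is a route to a path of $S$.* At least $t/(4\ell)$ of these contacts come from a single stage. In that stage, each pocket carries fewer than $K$ of them and each target receives at most $8\ell b$.

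View these routes as edges between pockets (including dummies) and paths of $S$, and take a maximal matching. It selects at least

$$\frac{t}{4\ell\,(K+8\ell b)}=\Omega(t/\ell^3)$$

disjoint routes, ending on distinct paths of $S$.

For a selected route from $a$ to $y\in s$, halve $s$ at $y$. Replace $a$ by its prefix up to $a_{\mathrm{lo}(a)}$, followed by the route and the part taken from $s$. Each such operation lowers $\Phi$ by at least $1/(10\ell)$. The total decrease is $\Omega(t/\ell^4)$.

*Type C: the contact is an edge from Step 1, or a route to a vertex of $W$.* Let $\Gamma\subseteq F$ be the union of:

- the graph $H$;
- the trees $J_i$ from all stages;
- the routes to vertices of $W$ that became contacts in any stage, each with its first vertex removed.

For each path of this type, put a token on the second vertex of its final contact.

By Lemma 3(a) and (c), every token is connected in $\Gamma$ to one of the trees. Each stage creates at most $t/K$ trees. So the tokens lie in at most $\ell t/K=t/8$ components.

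In one stage, a vertex lies in at most $\ell$ trees. Each tree contributes at most $K+1$ to its degree and at most $K$ tokens. The vertex also lies on at most $\max(K,8\ell b)$ contact routes of that stage. Summing over the stages and adding $H$, the degree plus the token count is $O(\ell^3)$ at every vertex.

Lemma 5 now gives $(t/4-t/8)/O(\ell^3)=\Omega(t/\ell^3)$ disjoint paths between tokens. Extend each by the first edges of its two contacts, and merge along it. This lowers $\Phi$ by $\Omega(t/\ell^3)$.

None of the three lower bounds depends on $\gamma$. Choose $\gamma$ so that each is at least $2\theta$. After covering $X$, the net decrease in Case 2 is at least $\theta$.

No operation increases $|S|$, so both cases give outcome (ii). This proves Proposition 6. ∎

## 5. From the reduction step to a DFS tree

**Lemma 7.** A path separator with at most 9 paths can be found with $O(\ell^5)$ applications of Proposition 6.

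*Proof.* Start with all vertices as one-vertex paths. While there are $k\ge10$ paths, run the following phase.

Put $\lceil k/2\rceil$ paths in $L$ and the rest in $S$. Then

$$\Phi\le\lceil k/2\rceil+\lfloor k/2\rfloor/10\le0.6k.$$

Apply Proposition 6 until outcome (i) occurs or $|L|\le k/4$. Each outcome (ii) lowers the nonnegative quantity $\Phi$ by $\Omega(k/\ell^4)$. So the phase takes $O(\ell^4)$ applications.

Throughout the phase, $|L|\le\Phi\le0.6k$ and $|S|\le k/2$. Outcome (i) leaves at most $0.66k$ paths, and the other stopping rule leaves at most $3k/4$. Hence there are $O(\ell)$ phases. ∎

The remaining argument is due to Aggarwal and Anderson [1]. We include it for completeness.

Call two vertices of a rooted tree *comparable* if one is an ancestor of the other. We grow a tree $T$ from the root while maintaining two properties:

- adjacent vertices of $G$ that both lie in $T$ are comparable;
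- the neighbors of each component of $G-V(T)$ are pairwise comparable.

Let $C$ be such a component and $x$ its deepest neighbor in $T$. We may hang below $x$ any path in $C$ that starts at a neighbor of $x$. Both properties persist, because this path and all neighbors of $C$ then lie on one path from the root. Different components can be extended simultaneously.

An *epoch* begins by applying Lemma 7 to every component of $G-V(T)$. It then runs $9\ell$ extension rounds. In each round, every current component that contains a remaining separator path does the following:

1. Find a path in the component from a neighbor of $x$ to a remaining separator path. Stop at its first vertex $y$ that lies on such a path $s$.
2. Halve $s$ at $y$, and continue along the part taken from $s$.
3. Hang the resulting path below $x$.

For each separator, the sum of $\beta$ over its remaining paths starts at no more than $9\ell$. It falls in every round until it is zero. So the epoch absorbs all the separators into $T$, and the largest component size at least halves. After at most $\ell$ epochs, $T$ is spanning and is a DFS tree.

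In total we use $O(\ell^6)$ rounds of Proposition 6, each run simultaneously on disjoint subgraphs, and $O(\ell^2)$ extension rounds.

## 6. Insertion-only streams: proof of Theorem 1

We keep $T$, all separator paths and all vertex labels in memory. Each of the following tasks takes one pass.

**Spanning forest of an induced subgraph.** Keep each edge that joins two current trees.

**Maximal matching of classes.** Match greedily.

**Maximal $K$-star packing.** Each unused center lists the distinct unused leaves seen next to it, with one witness edge for each. When a list reaches size $K$, form that star and delete its leaves from all lists. At the end, the list of an unused center contains all its unused neighbors, so the packing is maximal.

**Pocket lists.** For each pocket, list the fewer than $K$ paths $a\in A_0$ with $U_a$ adjacent to it, with one witness edge for each.

**One assignment $M_r$.** An edge from $U_a$ to a target offers that target to $a$. An edge from a pocket to a target offers it to every path on the pocket's list. Accept an offer if the path is in $A_{r-1}$ and still unassigned, and the target is not full. A route is stored as its first and last edges, and it follows the spanning tree of its pocket.

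Thus Lemma 3 takes $O(\ell)$ passes and Lemma 4 takes $O(\ell^2)$. Each of the $\ell$ stages takes $O(\ell)$ passes. Steps 3 and 4 and Sections 4.3–4.4 use only stored data. So Proposition 6 takes $O(\ell^2)$ passes.

An extension round takes one pass for a spanning forest and one for the deepest neighbors. Disjoint subgraphs share their passes. The total is $O(\ell^8)$ passes.

For space, note that we use only the components and degree bounds of $H$ and $\Gamma$. We may therefore replace each by a spanning forest whenever edges are added. The lists take $O(nK)$ words. The trees from one call to Lemma 3 take $O(n\ell)$ words, as do the pocket forests of all stages. The total is $O(n\ell)$ words of $O(\log n)$ bits. All computations are deterministic and take polynomial time. ∎

## 7. Other models: proof of Theorem 2

### 7.1 Three operations

Give each vertex a state of $\mathrm{polylog}\,n$ bits, including its identifier. A vertex may use private randomness and polylogarithmic local computation. We allow three operations.

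- **(O1)** Each vertex learns the sum, over its incident edges, of a given function of the two endpoint states. The function has polylogarithmic output length and running time.
- **(O2)** Compute a rooted spanning forest of a subgraph specified by such a function. Each vertex learns its parent.
- **(O3)** In a rooted forest contained in $G$, each vertex learns the sum of given values over its descendants, and the sum over its ancestors.

Call a task *easy* if polylogarithmically many operations solve it with high probability. The operations have the following costs.

**Turnstile streams.** Store all states. Operation (O1) takes one pass with counters, and (O3) takes none. Operation (O2) takes one pass and $\tilde O(n)$ bits, using a fresh copy of the spanning-forest sketch of Ahn, Guha and McGregor [2].

**CONGEST.** Operation (O1) takes polylogarithmically many rounds. Rooted spanning forests, subtree sums and ancestor sums take polylogarithmically many rounds of the Minor-Aggregation model, simultaneously on disjoint connected subgraphs. Each such round costs $\tilde O(D+\sqrt n)$ CONGEST rounds in general, and $\tilde O(D)$ rounds if a fixed minor is excluded. See Ghaffari and Zuzic [12].

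**PRAM.** Each operation takes $\tilde O(m)$ work and polylogarithmic depth, by parallel connectivity and Euler tours [19, 20].

It therefore suffices to show that the whole algorithm is easy.

### 7.2 Routine steps

Using (O2) and (O3), disjoint connected sets can simultaneously compute sums and broadcast values. Together with (O1), they can count their incident edges with a given property. Binary search on counts then finds a minimum, or the edge of a given rank. In particular, they can sample such an edge uniformly.

The minimal subtree containing specified vertices is found from subtree counts. Keep an edge exactly when specified vertices lie on both sides of it. This also lets us mark tree paths and re-root trees. Ancestor sums number the vertices along paths.

All degrees in $H$ and $\Gamma$ are polylogarithmic, so vertices can store their incident edges in these graphs. A class in Lemma 4 communicates through its component of $H$. A vertex of $T$ stores only its parent and depth.

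A pocket finds its list and witness edges by at most $K$ minimum computations. Through the witness edges it can exchange states with every listed path. It marks its fewer than $K$ routes one at a time.

These tools implement all the counting, marking, halving, merging and extension steps. Only the greedy primitives and Lemma 5 remain.

### 7.3 The greedy primitives

A maximal 1-star packing is a maximal bipartite matching. A maximal $b$-assignment is obtained from $b$ successive maximal matchings of the unassigned leaves. Indeed, each neighbor of a leaf that stays unassigned is matched all $b$ times.

To match classes, go through the bits of their identifiers. For each bit, maximally match the unmatched classes having bit 0 to those having bit 1. Any two classes differ in some bit, so the result is maximal.

It thus suffices to compute maximal $K$-star packings for $K=O(\ell)$.

In each of our instances, adjacency is witnessed by *incidences*. An incidence is an edge of $G$, or, in Step 2, a pocket-to-target edge together with a path on that pocket's list. In Step 4 and Type B, the incidences are the last edges of the routes, and a dummy pocket is simulated by the path that owns its route. A center and a leaf may share many incidences.

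Every center and every leaf can sum, over its incidences, a function of the two parties' states. For incidences through a pocket, the pocket holds the states of its listed paths and computes one sum for each. Hence counting, taking minima and uniform sampling over incidences are easy.

**Lemma 8.** In these instances, maximal $K$-star packing is easy.

*Proof.* Call a center *live* if it is unused and has at least $K$ unused neighbors. We repeat the following *sweep*.

Every unused leaf picks an independent uniform color from $\{1,\dots,K\}$. By repeated minima, every unused center lists up to $8K^2$ distinct unused neighbors. A live center with $d$ unused neighbors then forms $K$ disjoint groups of them:

- If $d<8K^2$, it takes $K$ singletons.
- Otherwise, it takes the $K$ color classes.

In the second case, Chebyshev's inequality and a union bound show that some group has fewer than $d/(2K)$ members with probability at most $4K^2/d\le1/2$. So in both cases, with probability at least $1/2$, every group has at least $d/(8K^2)$ members.

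A *candidate* consists of a live center and one incidence from each of its groups. Two candidates *conflict* if they share a center or a leaf. The sweep adds a maximal conflict-free set of candidates to the packing.

A live center that remains unused must have lost all members of one of its groups. So with probability at least $1/2$, it is used or loses a $1/(8K^2)$ fraction of its unused neighbors. After $O(K^2\log n)$ sweeps no center is live, with high probability.

To find the maximal conflict-free set, we simulate Luby's algorithm [17] implicitly, as Lotker, Patt-Shamir and Pettie [16] do for augmenting paths. Suppose the surviving candidates receive independent $\mathrm{Exp}(1)$ priorities. Selecting the local minima and deleting their neighbors removes at least half of the conflict edges in expectation [18].

A center computes its number $N$ of surviving candidates as a product of $K$ incidence counts. If $N>0$, it proposes a uniformly random one, with priority $\mathrm{Exp}(1)/N$. This has the same distribution as its minimum-priority candidate. A proposal is accepted if it has the smallest priority among the proposals at each of its leaves.

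The accepted proposals are conflict-free and include all local minima. So they remove at least as many conflict edges as the local minima would. There are $n^{O(K)}$ candidates, so $O(K\log n)$ iterations suffice with high probability. Only polynomially many priorities are actually drawn, so $O(\log n)$ significant bits determine all comparisons with high probability. ∎

### 7.4 Pairing

In Lemma 5, a vertex passes a token upward exactly when its subtree contains an odd number of tokens. Operation (O3) determines this. Each vertex then decides locally which of its own or incoming tokens to pass, and which two to choose.

The vertices that pass a given token form a path. These paths are disjoint for different tokens. Broadcasting along them lets us mark every $P_v$ and communicate along it.

In place of the 2-coloring, each $P_v$ flips a coin. It is kept if it gets heads and its parent, if it has one, gets tails. The kept paths are disjoint, and their expected fraction is at least $1/4$. So at least $1/8$ of the paths are kept with probability at least $1/7$. The best of $O(\log n)$ trials achieves the bound of Lemma 5 with high probability.

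Every step of the algorithm is therefore easy. A union bound over all calls, together with the costs in Section 7.1, proves Theorem 2. ∎

## References

1. A. Aggarwal, R. J. Anderson. A random NC algorithm for depth first search. *Combinatorica* 8, 1988.
2. K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
3. B. Awerbuch. A new distributed depth-first-search algorithm. *Information Processing Letters* 20, 1985.
4. Y.-J. Chang, M. Farach-Colton, T.-S. Hsu, M.-T. Tsai. Streaming complexity of spanning tree computation. STACS 2020. arXiv:2001.07672.
5. A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, T. Thierauf. Bipartite matching is in NC. ECCC TR26-100, 2026.
6. T.-M. Cheung, M.-T. Tsai, T.-C. Yen. A space separation for single-pass DFS trees in insertion-only and turnstile streams. arXiv:2612.02143, 2026.
7. M. Dinitz, M. M. Halldórsson, C. Newport. Distributed algorithms for minimum degree spanning trees. arXiv:1806.03365, 2018.
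8. R. Duan, S. Pettie. Connectivity oracles for graphs subject to vertex failures. *SIAM Journal on Computing* 49, 2020.
9. M. Farach-Colton, T.-S. Hsu, M. Li, M.-T. Tsai. Finding articulation points of large graphs in linear time. WADS 2015.
10. M. Ghaffari, C. Grunau, J. Qu. Nearly work-efficient parallel DFS in undirected graphs. SPAA 2023. arXiv:2304.09774.
11. M. Ghaffari, M. Parter. Near-optimal distributed DFS in planar graphs. DISC 2017.
12. M. Ghaffari, G. Zuzic. Universally-optimal distributed exact min-cut. PODC 2022. arXiv:2205.14967.
13. A. V. Goldberg, S. A. Plotkin, P. M. Vaidya. Sublinear-time parallel algorithms for matching and related problems. FOCS 1988.
14. B. Jauregui, P. Montealegre, I. Rapaport. Deterministic distributed DFS and other problems via cycle separators in planar graphs. arXiv:2504.21620, 2025.
15. S. Khan, S. K. Mehta. Depth first search in the semi-streaming model. STACS 2019. arXiv:1901.03689.
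16. Z. Lotker, B. Patt-Shamir, S. Pettie. Improved distributed approximate matching. *Journal of the ACM* 62, 2015.
17. M. Luby. A simple parallel algorithm for the maximal independent set problem. *SIAM Journal on Computing* 15, 1986.
18. Y. Métivier, J. M. Robson, N. Saheb-Djahromi, A. Zemmari. An optimal bit complexity randomized distributed MIS algorithm. *Distributed Computing* 23, 2011.
19. Y. Shiloach, U. Vishkin. An $O(\log n)$ parallel connectivity algorithm. *Journal of Algorithms* 3, 1982.
20. R. E. Tarjan, U. Vishkin. An efficient parallel biconnectivity algorithm. *SIAM Journal on Computing* 14, 1985.
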